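\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introden}{Theorem~\ref{thm:den}}
\newtheorem*{introsharp}{Corollary~\ref{cor:sharp}}
\newtheorem*{introslices}{Theorem~\ref{thm:slices}}
\newtheorem*{introhard}{Theorem~\ref{thm:hard}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cost}{\operatorname{cost}}

\title{Denominators and complexity of stable lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a surface of genus $g\geq 20$, every positive integer up to $2^{\lfloor g/20\rfloor}$ is the denominator of the stable length of some pseudo-Anosov on the curve graph. Hence Webb's exponential bound on these denominators, and his doubly exponential bound on the uniform power that preserves a geodesic, both have the optimal order of growth.

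We also show that every way of choosing geodesics in the curve graph has slices exponentially large in the genus, and that computing stable lengths or distances is NP-hard when the surface is part of the input.

The proofs rest on one construction, which makes a geodesic in the curve graph carry out a prescribed computation on $\lfloor g/20\rfloor$ bits.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be the oriented surface of genus $g$ with $p$ punctures, and suppose that $\xi(S)=3g+p-3$ is at least $2$. A mapping class $\phi$ acts on the curve graph of $S$ with \textit{stable length}
\[ \|\phi\|=\lim_{k\to\infty}\frac{d_S(c,\phi^kc)}{k}. \]
By Masur--Minsky \cite{MM99} this is positive exactly when $\phi$ is pseudo-Anosov. Bowditch \cite{Bow08} proved that a bounded power of each pseudo-Anosov preserves a bi-infinite geodesic, so that the stable lengths on $S$ are rational and have a common denominator.

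Webb \cite{Webb} made this effective through an exponential bound on `slices' of tight geodesics. He deduced bounds on the denominators, a bound on the asymptotic dimension of the curve graph, and an algorithm for stable lengths. The bound on the asymptotic dimension has since been made linear by Bestvina--Bromberg \cite{BB}, and Bell--Webb \cite{BW} have given an algorithm that runs in polynomial time on each fixed surface.

Here we determine the order of growth of the denominators. The exponentials in Webb's bounds turn out to be present in the curve graph itself.

\subsection{Denominators of stable lengths}

Write $q(S)$ for the largest denominator, in lowest terms, of a stable length on $S$. Write $e(S)$ for the least $e$ such that every pseudo-Anosov has a power with exponent in $\{1,\dots,e\}$ that preserves a geodesic. Write $m(S)$ for the least $m\geq1$ such that $\phi^m$ preserves a geodesic for every pseudo-Anosov $\phi$. By \cite[Theorem 6.3 and its proof]{Webb} there are uniform constants $K,K'$ with
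\begin{equation}\label{eq:webb}
q(S)\leq e(S)\leq K^{2\xi(S)},\qquad m(S)\leq \exp(\exp(K'\xi(S))).
\end{equation}

The best earlier lower bound on $q(S_{g,0})$ that we know of is quadratic in $g$. It comes from the theorem of Gadre--Tsai \cite{GT} that the least positive stable length has order $g^{-2}$. Our main result is the following.

\begin{introden}
Let $2\leq q\leq 2^{\lfloor g/20\rfloor}$ and $p\geq 0$. Then every $t\in\frac1q\Z$ with $t\geq q^2$ is the stable length of a pseudo-Anosov on $S_{g,p}$.
\end{introden}

Because every denominator in this range occurs, we can match both bounds in (\ref{eq:webb}).

\begin{introsharp}
Let $S=S_{g,p}$ with $n=\lfloor g/20\rfloor\geq1$. Then $e(S)\geq q(S)\geq 2^n$ and $m(S)\geq 2^{2^n-1}$. In particular, as $g\to\infty$ with $p=O(g)$,
\[ \log q(S)\asymp\log e(S)\asymp\log\log m(S)\asymp \xi(S). \]
\end{introsharp}

Each value of $\xi$ is attained by a surface with $p\leq 2$. So, as bounds in terms of $\xi(S)$, those in (\ref{eq:webb}) can be improved only in the values of $K$ and $K'$. We do not find the best constants, and we have not tried to optimize the number $20$. Our construction needs handles, and it does not settle the order of growth when $p$ is much larger than $g$.

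\begin{question}
For fixed $g$, is $q(S_{g,p})$ bounded by a polynomial in $p$?
\end{question}

\subsection{Slices of geodesics}

Let $\delta\geq 3$ be a uniform hyperbolicity constant for curve graphs. Let $c$ lie on a geodesic from $a$ to $b$, at distance more than $r+10\delta+1$ from both ends. Webb's bound \cite[Theorem 6.2]{Webb} says that the tight geodesics from the ball $N_r(a)$ to the ball $N_r(b)$ have, between them, at most $K^{\xi(S)}$ vertices in $N_{2\delta}(c)$. He also gave pairs of curves joined by exponentially many tight geodesics. Those examples leave open the possibility that a more selective class of geodesics has small slices. The next theorem rules this out.

\begin{introslices}
Let $g\geq 20$. There are a pseudo-Anosov $\phi$ on $S_{g,p}$ and a set $X$ of $2^{\lfloor g/20\rfloor}$ curves, of diameter at most $2$, such that the orbits $(\phi^ic)_{i\in\Z}$ for $c\in X$ are pairwise disjoint geodesics. Each finite segment of each of these is the only geodesic between its endpoints.
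\end{introslices}

Thus any class of geodesics that connects every pair of curves has slices of size at least $2^{\lfloor g/20\rfloor}$, with $r=2$ and with $c$ arbitrarily far from $a$ and $b$.

\subsection{Computing stable lengths}

The algorithms of Bell--Webb \cite{BW} compute distances and stable lengths in polynomial time once the surface is fixed. Baroni \cite{Baroni} decides whether $\|\phi\|>0$, and estimates distances up to multiplicative and additive errors, in time that is polynomial in $\xi(S)$ as well. We show that exact computation cannot be this fast unless $\mathrm{P}=\mathrm{NP}$. Inputs are encoded as in those papers, see Section \ref{sec:hard}.

\begin{introhard}
When the closed surface $S_{g,0}$ is part of the input, it is NP-hard to compute the stable length of a pseudo-Anosov, and it is NP-hard to compute the distance between two curves. Both remain NP-hard if an additive error bounded by a fixed polynomial in $g$ is allowed. If the exponential time hypothesis holds, then neither problem can be solved in time $2^{o(g)}N^{O(1)}$ on inputs of size $N$.
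\end{introhard}

\subsection{The construction}

We embed a graph in $S$ with connected complement, and use large subsurface projections to force geodesics through a sequence of translates of this graph. This use of the bounded geodesic image theorem is well known. Arguments of the same kind appear in Mangahas \cite{Man}, Ido--Jang--Kobayashi \cite{IJK}, Aougab--Taylor \cite{AT}, Watanabe \cite{Wat} and Baik--Kim \cite{BK}. The idea of getting exponentially many curves from independent binary choices is in \cite[Section 6.2]{Webb}.

We add two ingredients. First, we can prescribe which curves in one translate are disjoint from which curves in the next, using genus only linear in the number of binary choices. A geodesic then stores a binary word and modifies it as it goes. Second, the graph also carries curves that represent no word, and a geodesic could use these to bypass the computation. To prevent this we keep two registers, and move words from one to the other by steps that each admit a single word.

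\section{Background}\label{sec:background}

By a \textit{curve} we mean an isotopy class of essential, non-peripheral simple closed curves. Two curves \textit{miss} if they have disjoint representatives. The curve graph has the set $\mathcal{C}^0(S)$ of curves as its vertices, with an edge of length one between distinct curves that miss. Its metric is $d_S$. A constant is \textit{uniform} if it does not depend on the surface. All homeomorphisms that we construct preserve orientation.

\begin{defn}
A compact subsurface $\Sigma\subset S$, possibly disconnected, is \textit{roomy} if none of its components is a disc and $S-\Sigma$ is connected and has genus at least $2$.
\end{defn}

\begin{lem}\label{lem:roomy}
Let $\Sigma\subset S$ be roomy, and let $\gamma,\gamma'$ be simple closed curves in its interior that do not bound discs in $\Sigma$. Then they are essential and non-peripheral in $S$. Their geometric intersection numbers in $\Sigma$ and in $S$ agree. They are isotopic in $S$ if and only if they are isotopic in $\Sigma$.
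\end{lem}

\begin{proof}
A planar subsurface of $S$ with boundary in the interior of $\Sigma$ either contains the connected set $S-\Sigma$ or is disjoint from it. The first is impossible because $S-\Sigma$ has genus. So every such subsurface lies in $\Sigma$, and this proves the first claim.

Put $\gamma$ and $\gamma'$ in minimal position in $\Sigma$. By the above they bound no bigon in $S$, so they are in minimal position in $S$ \cite[Proposition 1.7]{FM}. If they are isotopic in $S$ then they are disjoint and cobound an annulus, which again lies in $\Sigma$.
\end{proof}

\begin{lem}\label{lem:coord}
Let $\iota_1,\iota_2\colon V\to S$ be orientation-preserving embeddings with roomy images. Let $z_k$ be a non-separating simple closed curve of $S-\iota_k(V)$. Then some homeomorphism $f$ of $S$ satisfies $f\iota_1=\iota_2$ and $f(z_1)=z_2$.
\end{lem}

\begin{proof}
Remove the interior of $\iota_k(V)$ and cut along $z_k$. The two resulting surfaces are connected, and have the same Euler characteristic and the same numbers of punctures and boundary components. By the classification of surfaces, the identification of their oriented boundaries extends to a homeomorphism.
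\end{proof}

Let $V$ be roomy and let $W$ be the closure of $S-V$. A curve $c$ \textit{cuts} $W$ if it has no representative in $V$. It then has a non-empty \textit{subsurface projection} $\pi_W(c)\subset\mathcal{C}^0(W)$, see \cite[Section 2]{MM00}. If $c$ is a curve of $W$ then $\pi_W(c)=\{c\}$. For curves that cut $W$, let $d_W(c,c')$ be the diameter of $\pi_W(c)\cup\pi_W(c')$ in the curve graph of $W$. This satisfies the triangle inequality and is natural under homeomorphisms. By \cite[Lemma 2.3]{MM00},
\begin{equation}\label{eq:lip}
d_W(c,c')\leq 3\quad\text{if $c$ misses $c'$ and both cut $W$.}
\end{equation}

We use the bounded geodesic image theorem in the following form.

\begin{thm}[Masur--Minsky \cite{MM00}; Webb \cite{WebbBGI} for uniformity]\label{thm:bgi}
There is a uniform constant $M$ such that $d_W(c,c')\leq M$ whenever $c$ and $c'$ are joined by a geodesic all of whose vertices cut $W$.
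\end{thm}

Periodic and reducible mapping classes have stable length zero. For pseudo-Anosovs we have the following bound, in which boundary components count as punctures.

\begin{thm}[Gadre--Tsai {\cite[Theorem 5.1]{GT}}]\label{thm:gt}
There is a uniform $\epsilon_0>0$ such that every pseudo-Anosov on a surface $Y$ with $\xi(Y)\geq2$ has stable length at least $\epsilon_0/\chi(Y)^2$.
\end{thm}

By the triangle inequality, a mapping class moves every curve by at least its stable length.

\section{Prescribing disjointness}\label{sec:prescribe}

In this section we place two copies of a graph on $S$ so that their edges cross in a given pattern. The pattern may have quadratically many crossings while the genus stays linear.

Let $G$ be a finite ribbon graph, that is, a graph with a cyclic order on the half-edges at each vertex. We assume that all valences are at least $3$, and we allow $G$ to be disconnected. Let $E(G)$ be its set of edges and let $V$ be the oriented surface obtained by thickening it. Suppose that $V$ is embedded in $S$ as a roomy subsurface, preserving orientation. Let $W$ be the closure of $S-V$, and fix a non-separating curve $z$ of $W$.

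Write $\V\subset\mathcal{C}^0(S)$ for the set of curves with a representative in $V$. These are exactly the curves that do not cut $W$, and they all miss $z$. By Lemma \ref{lem:roomy}, each $c\in\V$ determines a closed edge path in $G$ without backtracking, unique up to its starting point and direction. The \textit{support} $\supp(c)\subset E(G)$ is the set of edges that this path uses.

A \textit{block} is a product $E\times F$ of non-empty subsets of $E(G)$, and its \textit{weight} is $|E|+|F|-1$. A relation $R\subset E(G)\times E(G)$ has \textit{weight at most} $w$ if it is a union of blocks whose weights sum to at most $w$.

\begin{prop}\label{prop:realize}
Let $R$ have weight at most $w$, and suppose that $R$ meets $E(G_1)\times E(G_2)$ for every ordered pair $G_1,G_2$ of components of $G$, equal or not. If $g\geq w-2\chi(G)+3$, then there is a mapping class $f$ of $S$ such that $fz=z$ and, for all $c,c'\in\V$,
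\[
d_S(c,fc')=\begin{cases}
1&\text{if }(\supp(c)\times\supp(c'))\cap R=\emptyset,\\
2&\text{otherwise.}
\end{cases}
\]
\end{prop}

\begin{proof}
Let $G'$ be a second copy of $G$, and write $R$ as a union of blocks of total weight at most $w$. For each block $E\times F$, take a new subdivision point on each edge of $G$ in $E$ and on each edge of $G'$ in $F$. Identify these $|E|+|F|$ points to a single vertex. Doing so for all blocks turns $G\sqcup G'$ into a graph $\Gamma$. It is connected by the hypothesis on components, and $-\chi(\Gamma)\leq w-2\chi(G)$.

We make $\Gamma$ a ribbon graph, keeping the cyclic orders at the old vertices. For the vertex of a block $E\times F$, draw a square containing $|E|$ disjoint horizontal segments and $|F|$ disjoint vertical segments, each running from side to side. Assign the horizontal segments to the edges in $E$ and the vertical ones to the edges in $F$. The two ends of a segment stand for the two half-edges at the corresponding subdivision point. Order the half-edges as these ends occur around the square.

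Let $\Sigma$ be the thickening of $\Gamma$, with these squares as the discs of the new vertices. Then $G$ embeds in $\Sigma$ using the horizontal segments, and $G'$ embeds using the vertical ones. Both embeddings respect the ribbon structure. An edge $e_1$ of $G$ meets the copy in $G'$ of an edge $e_2$ if and only if $(e_1,e_2)\in R$. In each band and each vertex disc of $\Sigma$, every component of the complement of $G$ meets $\partial\Sigma$. Hence every component of $\Sigma-G$ meets $\partial\Sigma$. The same holds for $G'$.

Suppose that $\Sigma$ has genus $h$ and $b$ boundary components. Then
\[ h+b-1\leq 1-\chi(\Sigma)\leq g-2. \]
Glue to all of $\partial\Sigma$ a connected surface $Z$ with $b$ boundary components, $p$ punctures and genus $g-(h+b-1)\geq2$. The result is homeomorphic to $S$, and $\Sigma$ is roomy in it. By the previous paragraph, thin regular neighbourhoods of $G$ and of $G'$ are roomy too, and a non-separating curve of $Z$ is non-separating in the complement of either. By Lemma \ref{lem:coord} we may identify $\Sigma\cup Z$ with $S$ so that $G$ has its given embedding and this curve is $z$. The same lemma gives a homeomorphism $f$ that preserves $z$ and restricts to the canonical map $G\to G'$.

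Let $c,c'\in\V$. Both $c$ and $fc'$ miss $z$, so $d_S(c,fc')\leq2$. The maps $G\to\Gamma$ and $G'\to\Gamma$ are immersions whose images have no edge in common. So $c$ and $fc'$ are represented in $\Gamma$ by closed paths without backtracking that share no edge. They are therefore not homotopic in $\Sigma$, and $c\neq fc'$ by Lemma \ref{lem:roomy}.

If $\supp(c)\times\supp(c')$ is disjoint from $R$, then $c$ and $fc'$ are homotopic into disjoint subgraphs of $S$. Hence they miss, and their distance is $1$.

Otherwise the two paths visit the vertex of some block, one horizontally and the other vertically. Lift them to lines through a common lift of this vertex in the universal cover of $\Gamma$, which is a planar tree. The four half-edges of the lines alternate around that vertex, so the ends of the lines are linked. Thus $c$ and $fc'$ have positive intersection number in $\Sigma$. By Lemma \ref{lem:roomy} they do in $S$ as well, and their distance is $2$.
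\end{proof}

\section{Forcing geodesics}\label{sec:force}

We now compose the mapping classes from Section \ref{sec:prescribe} in such a way that distances can be read off exactly. We keep the notation $V,W,\V,z$.

Fix a homeomorphism $\theta$ of $S$ that is the identity on $V$ and satisfies
\begin{equation}\label{eq:theta}
d_W(z,\theta z)>2M+6.
\end{equation}
By Theorem \ref{thm:gt}, a large power of a pseudo-Anosov of $W$ will do. Note that $\theta$ fixes every curve of $\V$.

\begin{prop}\label{prop:force}
Let $f_1,\dots,f_k$ be mapping classes with $f_iz=z$ and $\V\cap f_i\V=\emptyset$, where $k\geq1$. Put $h_0=\mathrm{id}$ and $h_i=\theta f_1\theta f_2\cdots\theta f_i$. Then for all $c_0,c_k\in\V$,
\[ d_S(c_0,h_kc_k)=\min_{c_1,\dots,c_{k-1}\in\V}\ \sum_{i=1}^k d_S(c_{i-1},f_ic_i). \]
Moreover, every geodesic from $c_0$ to $h_kc_k$ passes in order through $h_1c_1,\dots,h_{k-1}c_{k-1}$ for some sequence that attains the minimum.
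\end{prop}

\begin{proof}
Put $\V_i=h_i\V$ and $W_i=h_iW$, so that $\V_i$ is the set of curves that do not cut $W_i$. Since $\theta$ fixes $\V$ pointwise, for $c,c'\in\V$ we have
\begin{equation}\label{eq:step}
d_S(h_{i-1}c,h_ic')=d_S(c,\theta f_ic')=d_S(c,f_ic').
\end{equation}
In particular $\V_{i-1}\cap\V_i=\emptyset$.

Let $0<i<k$, and let $y=h_{i-1}c\in\V_{i-1}$ and $y'=h_{i+1}c'\in\V_{i+1}$. Both cut $W_i$. The curve $h_i^{-1}y=f_i^{-1}c$ misses $z$, and the curve $h_i^{-1}y'=\theta f_{i+1}c'$ misses $\theta z$. So (\ref{eq:lip}) and (\ref{eq:theta}) give
\begin{equation}\label{eq:big}
d_{W_i}(y,y')\geq d_W(z,\theta z)-6>2M.
\end{equation}

We claim that for $1\leq i\leq k$, every geodesic from $c_0$ to a curve of $\V_i$ has a vertex in $\V_{i-1}$. For $i=1$ that vertex is $c_0$. Assume the claim for some $i<k$. As $\V_{i-1}$ and $\V_i$ are disjoint, it implies
\[ d_S(c_0,\V_{i-1})<d_S(c_0,\V_i). \]
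So if $y\in\V_{i-1}$ is closest to $c_0$, then a geodesic from $c_0$ to $y$ avoids $\V_i$. Theorem \ref{thm:bgi} gives $d_{W_i}(c_0,y)\leq M$. By (\ref{eq:big}) we get $d_{W_i}(c_0,y')>M$ for every $y'\in\V_{i+1}$. By Theorem \ref{thm:bgi} again, every geodesic from $c_0$ to $y'$ meets $\V_i$. This proves the claim.

Apply the claim to a geodesic from $c_0$ to $h_kc_k$, and then repeatedly to its initial segments. We find that it passes in order through vertices $h_ic_i\in\V_i$. By (\ref{eq:step}) its length is $\sum_i d_S(c_{i-1},f_ic_i)$. By (\ref{eq:step}) and the triangle inequality, no other sequence gives a smaller sum.
\end{proof}

\section{Constructing pseudo-Anosovs from programs}\label{sec:programs}

In this section we choose the graph and the relations. The outcome is Theorem \ref{thm:program}, which turns our questions about the curve graph into finite combinatorics. From now on $n=\lfloor g/20\rfloor\geq1$.

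\subsection{Registers}

A \textit{register} is a graph with vertex set $\Z/n$ and with two edges from $j$ to $j+1$ for each $j$. Let $G$ be the disjoint union of two registers $A$ and $B$, with any ribbon structure. We call their edges $a_j^\epsilon$ and $b_j^\epsilon$, where $j\in\Z/n$ and $\epsilon\in\Z/2$. Note that $\chi(G)=-2n$.

The thickening $V$ of $G$ has a roomy embedding in $S$. Indeed, gluing a connected surface of genus $2$ to all of $\partial V$ gives a surface of genus at most $2n+4\leq g$, and we may add handles and punctures to the complement of $V$. Fix such an embedding, and fix $z$ and $\theta$ as before.

For $x\in(\Z/2)^n$, the edges $a_j^{x_j}$ form an embedded cycle, which gives a curve $a_x\in\V$. Define $b_x$ in the same way. We call these $2^{n+1}$ distinct curves \textit{words}. Since essential simple closed curves are not proper powers, a curve of $\V$ whose support is contained in that of a word is equal to that word.

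\subsection{Rules}

Let $U$ and $U'$ each be one of the two registers. Write $u_j^\epsilon,u_x$ for the edges and words of $U$, and $v_j^\epsilon,v_x$ for those of $U'$. Given a set $F\subset E(U)$ and a vector $s\in(\Z/2)^n$, the corresponding \textit{rule} from $U$ to $U'$ is the relation
\[ R(F,s)=\bigl(F\times E(U')\bigr)\cup\bigl\{(u_j^\epsilon,v_j^{\epsilon+s_j+1}) : j\in\Z/n,\ \epsilon\in\Z/2\bigr\}. \]
If $F$ is empty then this is a union of $2n$ blocks of weight one. Otherwise it is the union of the block $F\times E(U')$ and $2n-|F|$ blocks of weight one. In both cases it is non-empty and has weight at most $4n-1$.

Let $c,c'\in\V$ be supported in $U$ and $U'$ respectively. We say that the step $c\to c'$ is \textit{free} for the rule if $\supp(c)\times\supp(c')$ is disjoint from $R(F,s)$.

\begin{lem}\label{lem:rule}
If $c\to c'$ is free, then $\supp(c)\cap F=\emptyset$. If in addition one of $c,c'$ is a word, then $c=u_x$ and $c'=v_{x+s}$ for some $x$. Conversely, $u_x\to v_{x+s}$ is free whenever $\supp(u_x)\cap F=\emptyset$.
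\end{lem}

\begin{proof}
The first and last statements are immediate from the definition. Suppose that the step is free. If $c=u_x$, then $c'$ avoids $v_j^{x_j+s_j+1}$ for every $j$, so $c'=v_{x+s}$. If $c'=v_y$, then $c$ avoids $u_j^{y_j+s_j+1}$ for every $j$, so $c=u_{y+s}$.
\end{proof}

We need five kinds of rule. Here $e_j$ is the $j$th standard basis vector.
\begin{itemize}
\item \textsf{copy} has $F=\emptyset$ and $s=0$. Its free steps between words are $u_x\to v_x$.
\item \textsf{flip}$(j)$ has $F=\emptyset$ and $s=e_j$. Its free steps between words are $u_x\to v_{x+e_j}$.
\item \textsf{test}$(j,\epsilon)$ has $F=\{u_j^{\epsilon+1}\}$ and $s=0$. Its free steps between words are $u_x\to v_x$ with $x_j=\epsilon$.
\item \textsf{send}$(x,y)$ has $F=E(U)-\supp(u_x)$ and $s=x+y$. Among all steps, between words or not, only $u_x\to v_y$ is free.
\item \textsf{stop} has $F=E(U)$. It has no free steps.
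\end{itemize}

\subsection{Programs}

An \textit{instruction} $I$ is a choice of rule for each of the four ordered pairs of registers. When we describe an instruction, any pair that we do not mention has the rule \textsf{stop}. Each curve of $\V$ is supported in exactly one register, so it makes sense to ask whether a step $c\to c'$ is free for $I$. Two instructions will be used repeatedly:
\begin{itemize}
\item $H$ is \textsf{copy} from $A$ to $A$ and \textsf{copy} from $B$ to $B$;
\item $J$ is \textsf{copy} from $B$ to $A$.
\end{itemize}

The union of the four rules of an instruction has weight at most $w=16n-4$, and
\[ w-2\chi(G)+3=20n-1\leq g. \]
So Proposition \ref{prop:realize} applies to it. For each instruction $I$, fix a mapping class $f_I$ given by that proposition.

A \textit{program} of length $L\geq1$ is a sequence $P=I_1\cdots I_L$ of instructions. We put
\[ \phi_P=\theta f_{I_1}\theta f_{I_2}\cdots\theta f_{I_L}. \]
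Thus $\phi_P^k$ is the mapping class of the program $P^k$ that repeats $P$ a total of $k$ times. A \textit{run} of $P$ is any sequence $c_0,\dots,c_L\in\V$. Its \textit{cost} is the number of $i$ for which $c_{i-1}\to c_i$ is not free for $I_i$. Write $\cost_P(c,c')$ for the least cost of a run from $c$ to $c'$.

\begin{thm}\label{thm:program}
Let $P$ be a program of length $L$. Then for all $c,c'\in\V$,
\[ d_S(c,\phi_Pc')=L+\cost_P(c,c'). \]
The mapping class $\phi_P$ is pseudo-Anosov, and for each $c\in\V$,
\[ \|\phi_P\|=L+\lim_{k\to\infty}\frac{\cost_{P^k}(c,c)}{k}. \]
\end{thm}

\begin{proof}
By Proposition \ref{prop:realize}, $d_S(c,f_Ic')$ is $1$ if $c\to c'$ is free for $I$, and is $2$ if not. In particular $\V\cap f_I\V=\emptyset$. The first formula now follows from Proposition \ref{prop:force}. Applying it to $P^k$ gives the second. Finally $\|\phi_P\|\geq L>0$, so $\phi_P$ is pseudo-Anosov.
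\end{proof}

\section{Proofs and bounds}

\subsection{Lower bounds on denominators}

We use a program that counts. A run can advance the counter at no cost, but it has to pay once the counter is exhausted.

\begin{thm}\label{thm:den}
Let $2\leq q\leq 2^{\lfloor g/20\rfloor}$ and $p\geq 0$. Then every $t\in\frac1q\Z$ with $t\geq q^2$ is the stable length of a pseudo-Anosov on $S_{g,p}$.
\end{thm}

\begin{proof}
Choose distinct vectors $x(1),\dots,x(q-1)\in(\Z/2)^n$. For $1\leq i\leq q-2$, let $C_i$ be the instruction
\[ \textsf{copy}\text{ from $A$ to $A$},\quad \textsf{copy}\text{ from $B$ to $B$},\quad \textsf{send}(x(i),x(i+1))\text{ from $A$ to $B$}. \]
A \textit{round} is a program of the form $H^lC_1\cdots C_{q-2}J$ with $l\geq0$. We make two claims about any concatenation of $q$ rounds.

\medskip
\noindent\textit{Claim 1. Every run has cost at least $1$.}

Suppose that some run has cost $0$, and let $y_k$ be its curve at the end of the $k$th round, for $1\leq k\leq q$. Every free step for $J$ goes from $B$ to $A$. So for $1\leq k\leq q-1$, the run begins round $k+1$ in $A$, and it is in $B$ just before the last instruction of that round. Neither $H$ nor any $C_i$ has a free step from $B$ to $A$. Hence the run passes from $A$ to $B$ exactly once during this round. That step must be $a_{x(i)}\to b_{x(i+1)}$ for some $1\leq i\leq q-2$.

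All the other steps of the round are free for the rule \textsf{copy}. Applying Lemma \ref{lem:rule} backwards and forwards from that step, we find $y_k=a_{x(i)}$ and $y_{k+1}=a_{x(i+1)}$. Therefore $y_1,\dots,y_q$ are words $a_{x(i)}$ with strictly increasing indices $i\in\{1,\dots,q-1\}$. This is impossible.

\medskip
\noindent\textit{Claim 2. Some run from $b_{x(1)}$ to $b_{x(1)}$ has cost $1$.}

In the first round, stay at $b_{x(1)}$ until $J$, and then step to $a_{x(1)}$. In round $k$, for $2\leq k\leq q-1$, stay at $a_{x(k-1)}$ until $C_{k-1}$. Use that instruction to step to $b_{x(k)}$, stay there until $J$, and then step to $a_{x(k)}$. In round $q$, stay at $a_{x(q-1)}$ until $J$, and then step to $b_{x(1)}$. Every step is free except the last one.

\medskip
Write $t=L+r/q$ with integers $L$ and $1\leq r\leq q$. Then $L\geq q^2-1\geq r(q-1)$. A round may have any length from $q-1$ upwards, so there is a program $P$ of length $L$ made of exactly $r$ rounds. The program $P^{qk}$ splits into $rk$ groups of $q$ rounds. By the two claims,
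\[ \cost_{P^{qk}}(b_{x(1)},b_{x(1)})=rk. \]
By Theorem \ref{thm:program}, $\phi_P$ is pseudo-Anosov and $\|\phi_P\|=L+r/q=t$.
\end{proof}

\begin{cor}\label{cor:sharp}
Let $S=S_{g,p}$ with $n=\lfloor g/20\rfloor\geq1$. Then $e(S)\geq q(S)\geq 2^n$ and $m(S)\geq 2^{2^n-1}$. In particular, as $g\to\infty$ with $p=O(g)$,
\[ \log q(S)\asymp\log e(S)\asymp\log\log m(S)\asymp \xi(S). \]
\end{cor}

\begin{proof}
Suppose that $\phi$ is pseudo-Anosov and that $\phi^k$ preserves a geodesic, where $k\geq1$. As $\phi^k$ has no finite orbit, it translates this geodesic by the integer $k\|\phi\|$. So the denominator of $\|\phi\|$ divides $k$.

Taking $t=q^2+1/q$ in Theorem \ref{thm:den} shows that each $q$ with $2\leq q\leq 2^n$ is a denominator. Hence $e(S)\geq q(S)\geq2^n$, and $m(S)$ is a multiple of $\operatorname{lcm}(1,\dots,2^n)$. We have $\operatorname{lcm}(1,\dots,N)\geq2^{N-1}$ for all $N$, by \cite{Nair} when $N\geq7$ and by inspection otherwise. The matching upper bounds are (\ref{eq:webb}).
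\end{proof}

\subsection{Lower bounds on slices}

\begin{thm}\label{thm:slices}
Let $g\geq 20$. There are a pseudo-Anosov $\phi$ on $S_{g,p}$ and a set $X$ of $2^{\lfloor g/20\rfloor}$ curves, of diameter at most $2$, such that the orbits $(\phi^ic)_{i\in\Z}$ for $c\in X$ are pairwise disjoint geodesics. Each finite segment of each of these is the only geodesic between its endpoints.
\end{thm}

\begin{proof}
Take $\phi=\phi_H$ and $X=\{a_x : x\in(\Z/2)^n\}$. Every curve of $X$ misses $z$, so $X$ has diameter at most $2$.

The constant run of $H^k$ at $a_x$ has cost $0$, so $d_S(a_x,\phi^ka_x)=k$ by Theorem \ref{thm:program}. By Lemma \ref{lem:rule} it is the only run of cost $0$ that starts at $a_x$. By the last part of Proposition \ref{prop:force}, every geodesic from $a_x$ to $\phi^ka_x$ therefore contains $\phi^ia_x$ for $0\leq i\leq k$. Having length $k$, it contains no other vertex.

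Finally $d_S(a_x,\phi^ka_y)\geq k$ for all $k\geq1$, and $a_x\neq a_y$ when $x\neq y$. So the orbits are pairwise disjoint.
\end{proof}

\subsection{Hardness of computing stable lengths and distances}\label{sec:hard}

We encode inputs as in \cite{BW,Baroni}. The closed surface $S$ is given by a triangulation $\mathcal{T}$ with a single vertex $*$. A curve is given by its normal coordinates, written in binary. A mapping class $\phi$ is given by a sequence of flips and relabellings of edges that leads from $\mathcal{T}$ to $\phi(\mathcal{T})$. Composition corresponds to concatenation of sequences. A flip at most doubles the largest coordinate of a curve, so the image of a curve under a mapping class can be computed in polynomial time.

The \textit{exponential time hypothesis} \cite{IP} asserts that for some $\epsilon>0$, no algorithm decides $3$-SAT on $n$ variables in time $O(2^{\epsilon n})$.

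To carry out our construction in polynomial time we use two standard facts.
\begin{enumerate}
\item Suppose we are given triangulations of two homeomorphic compact, connected, oriented surfaces, and an orientation-preserving simplicial identification of their boundaries. Then in polynomial time we can extend it to a piecewise linear homeomorphism, presented as an isomorphism of subdivisions. This is the effective form of the classification of surfaces \cite{VY,LPVV}. One cuts each surface along arcs joining its boundary components, then along a canonical system of loops, and matches up the resulting discs.
\item If two triangulations with the single vertex $*$ are not isotopic relative to $*$, then some flip of the first reduces their intersection number \cite{Mosher}, see also \cite{DP}. So if they cross $k$ times, then trying each flip at each stage finds a sequence of at most $k$ flips between them, in time polynomial in $k$ and $g$.
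\end{enumerate}

\begin{lem}\label{lem:effective}
Let $S=S_{20n,0}$. The choices in Section \ref{sec:programs} can be made so that the coordinates of the word $a_0$, a flip sequence for $\theta$, and a flip sequence for $f_I$ for any given instruction $I$, can all be computed in time polynomial in $n$.
\end{lem}

\begin{proof}
For an instruction $I$, let $S_I=\Sigma\cup Z$ be the surface built in the proof of Proposition \ref{prop:realize}. That construction is explicit. It gives a triangulation of $S_I$ of polynomial size in which $G$, $G'$, $z$ and a further point $*\in Z$ are subcomplexes. Use (1) to identify $(S,*)$ with $(S_H,*)$. This fixes $G$ and $z$ in $S$, and gives the coordinates of $a_0$.

Now apply (1) to complements of regular neighbourhoods, as in Lemma \ref{lem:coord}. We get homeomorphisms $\iota,\iota'\colon S\to S_I$ that take $(G,z,*)$ to $(G,z,*)$ and to $(G',z,*)$ respectively. Put $f_I=\iota^{-1}\iota'$. This is a composition of boundedly many piecewise linear maps of polynomial size. So we can compute $f_I(\mathcal{T})$, and it crosses $\mathcal{T}$ polynomially many times. By (2) we obtain a flip sequence for $f_I$.

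Finally, use (1) to identify $W$ with a standard model. Penner's construction \cite{Penner} gives a pseudo-Anosov $\psi$ of $W$ as a product of $O(n)$ Dehn twists, about curves that cross $\mathcal{T}$ polynomially many times. By (2) each of these twists has a flip sequence that we can compute in polynomial time. Since $M$ is uniform, Theorem \ref{thm:gt} shows that $\theta=\psi^{Dn^2}$ satisfies (\ref{eq:theta}) for a uniform integer $D$. Concatenation gives a flip sequence for $\theta$.
\end{proof}

\begin{thm}\label{thm:hard}
When the closed surface $S_{g,0}$ is part of the input, it is NP-hard to compute the stable length of a pseudo-Anosov, and it is NP-hard to compute the distance between two curves. Both remain NP-hard if an additive error bounded by a fixed polynomial in $g$ is allowed. If the exponential time hypothesis holds, then neither problem can be solved in time $2^{o(g)}N^{O(1)}$ on inputs of size $N$.
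\end{thm}

\begin{proof}
Let $\Phi$ be an instance of $3$-SAT in the variables $x_1,\dots,x_n$, and put $g=20n$. We build a program from two kinds of piece.

For each $j$ take the following two instructions. The first is \textsf{copy} from $A$ to $A$ and \textsf{flip}$(j)$ from $A$ to $B$. The second is \textsf{copy} from $A$ to $A$ and \textsf{copy} from $B$ to $A$. By Lemma \ref{lem:rule}, the runs of cost $0$ through this pair that start at $a_x$ end at $a_x$ or $a_{x+e_j}$, and both occur. Let $Q$ be the concatenation of these $n$ pairs. Then the runs of $Q$ of cost $0$ that start at $a_x$ end at words of $A$, and every word of $A$ occurs.

For each literal `$x_j=\epsilon$' of a given clause take the instruction
\[ \textsf{copy}\text{ from $A$ to $A$},\quad \textsf{copy}\text{ from $B$ to $B$},\quad \textsf{test}(j,\epsilon)\text{ from $A$ to $B$}, \]
and follow these instructions by $J$. A run of cost $0$ that starts at $a_x$ must pass to $B$ before $J$. So such a run exists if and only if $x$ satisfies the clause, and it then ends at $a_x$. Let $T$ be the concatenation of these pieces over all clauses.

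Let $I_0$ be the instruction \textsf{send}$(0,0)$ from $A$ to $A$. Put $P=I_0\,Q\,T\,Q$, let $L$ be its length, and put $\phi=\phi_P$. The only free step for $I_0$ is $a_0\to a_0$. So if $\Phi$ is unsatisfiable then $P$ has no run of cost $0$, whatever the endpoints. If $\Phi$ is satisfiable then $P$ has a run of cost $0$ from $a_0$ to $a_0$. By Theorem \ref{thm:program}, $\phi$ is pseudo-Anosov, and for every $k\geq1$,
\begin{align*}
d_S(a_0,\phi^ka_0)&=\|\phi^k\|=kL &&\text{if $\Phi$ is satisfiable},\\
d_S(a_0,\phi^ka_0)&\geq\|\phi^k\|\geq kL+k &&\text{otherwise}.
\end{align*}

By Lemma \ref{lem:effective} we can compute $\phi^k$, $a_0$ and $\phi^ka_0$ in time polynomial in $k$ and the size of $\Phi$. Taking $k=1$ proves NP-hardness. Taking $k$ greater than twice the permitted error proves the second statement. Finally, we may assume that $\Phi$ has no repeated clause, so that its size is polynomial in $n$. As $g=20n$, an algorithm for either problem with running time $2^{o(g)}N^{O(1)}$ would then decide $3$-SAT in time $2^{o(n)}$.
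\end{proof}

\end{document}
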